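\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{subsection}

\renewcommand{\O}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\wt}{\widetilde}
\newcommand{\Om}{\Omega^{\log}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title{Toroidal towers and birational maps}
\author{Claude}
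\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every birational map of smooth projective varieties in characteristic zero is a composition of blowups and blowdowns whose centers are transverse intersections of two smooth divisors. Blowups of this kind also suffice to principalize any ideal. Both results use only two operations on a normal crossings pair: adding a smooth divisor to the boundary, and subdividing two-dimensional cones of its fan. It follows that every subvariety is the birational image of a smooth complete intersection in a tower of such blowups. This removes the restriction on dimension from a resolution theorem of Koll\'ar and Voisin.
\end{abstract}

\maketitle

\section*{Introduction}

In characteristic zero, blowups with smooth centers are enough to principalize any ideal, by Hironaka's theorem \cite{Hir1}. Together with their inverses they generate all birational maps of smooth projective varieties, by the weak factorization theorem of Abramovich, Karu, Matsuki and W{\l}odarczyk \cite{AKMW}, \cite{Wlo2}. Neither theorem restricts the codimension of the centers or their normal bundles. The problem treated in this paper is whether the simplest centers suffice, namely transverse intersections of two smooth divisors.

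In combinatorial settings the answer is known to be yes. Alexander \cite{Ale} showed that stellar equivalence of simplicial complexes is generated by subdivisions of edges. Monomial ideals can be principalized by blowing up strata of codimension two \cite{DP}, \cite{Gow}. The toric factorization theorem of Morelli \cite{Mor} and W{\l}odarczyk \cite{Wlo1} also needs only such strata, because the blowup of a deeper stratum can be traded for them (see \cite{DK}). These arguments depend on the center being an intersection of smooth divisors. A general center is such an intersection only locally. A plane in a smooth quadric fourfold, for instance, lies on no smooth divisor at all, by the Lefschetz theorem.

The closest global result that we know is due to Koll\'ar and Voisin \cite{KV}, and is the geometric input to their theorem on smoothing cycles. They show that a smooth subvariety $Z$ of a smooth projective variety $X$ with $4\dim Z<\dim X$ becomes the image of a complete intersection after a sequence of blowups. Their centers are smooth zero loci of sections of vector bundles. In another direction, Tevelev \cite{Tev} showed that a resolution is induced by a single toric morphism after a change of embedding. This does not express it in terms of smooth blowups of the given variety.

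We solve the problem in every dimension. Starting from a smooth projective variety with a simple normal crossings boundary, we allow two moves. One may add a smooth transverse divisor to the boundary, or blow up the intersection of two boundary divisors. A sequence of these moves is called a \emph{tower}. We show that every birational map of smooth projective varieties is a composition of towers and their inverses (Theorem~\ref{thm:factorization}), and that every nonzero ideal is principalized by a tower (Theorem~\ref{thm:resolution}). The conclusion of Koll\'ar and Voisin then holds for every subvariety, whatever its dimension and singularities, with all the vector bundles being sums of two line bundles (Corollary~\ref{cor:subvarieties}). Our centers necessarily leave the locus where the given map fails to be an isomorphism (\S\ref{section:scholium}). We also make no claim that the blowups can all be placed before the blowdowns. Even with arbitrary smooth centers, that is the strong factorization conjecture, recently proved for threefolds by Tschinkel and Zhang \cite{TZ}.

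Here is the plan of the proof. The second move is the geometric realization of a subdivision of a fan. The technique of solving a combinatorial problem and realizing the solution compatibly with base change is that of \cite{KKMS} and \cite{Kat}; it is set up for general log spaces in \cite{GM}. We use it to pull towers back along log smooth maps (\S\ref{section:basechange}). To deal with a blowup $Y\to X$, we may therefore replace $Y$ by the general member of any family of modifications whose total space is log smooth over $Y$. This freedom is used twice. First, general hypersurfaces through the center reduce the problem to centers which are divisors in a stratum and whose class extends to $X$ (\S\ref{section:centers}). The idea of passing general hypersurfaces through a subvariety and treating their singular loci by induction goes back to \cite{Hir2} and \cite{KV}. Second, such a divisor becomes a complete intersection once the normal bundle of the stratum is twisted. The twist leaves a residual center behind, but the residual centers lie over more and more hyperplane sections, and eventually disappear (\S\ref{section:divisors}). The theorems of Hironaka and of weak factorization enter only in \S\ref{section:main}.

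\setcounter{tocdepth}{2}
\table\-ofcontents

\section{Pairs}

This section fixes terminology and collects standard facts about normal crossings. We work over an algebraically closed field $k$ of characteristic zero. \emph{Coordinates} at a closed point are a regular system of parameters there.

\subsection{Basic notions}

A \emph{pair} is a smooth quasi-projective scheme $X$ of pure dimension with a reduced simple normal crossings divisor $D_X$, its \emph{boundary}. We allow $X$ to be disconnected and $D_X$ to be empty. A \emph{morphism of pairs} is a morphism $f:Y\to X$ with $f^{-1}(D_X)\subseteq D_Y$ as sets.

A \emph{branch} is a union of pairwise disjoint irreducible components of $D_X$. A \emph{stratum} of codimension $s$ is a union of connected components of $D_1\cap\dots\cap D_s$, where the $D_i$ are branches, no two with a common component. For $s=0$ this intersection means $X$.

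A closed subscheme $W\subseteq X$ is \emph{transverse} of codimension $r\geq0$ if, at each of its points, it has $r$ equations which, together with the equations of the boundary components through the point, are part of a coordinate system. A \emph{center} is a closed subscheme $Z$ of pure positive codimension such that, at each of its points, $Z$ and the boundary components are coordinate subspaces for one system of coordinates. A nowhere dense transverse subscheme of a stratum is a center, and every connected center arises in this way. Strata and centers are themselves pairs: on a connected component, the boundary is cut out by those components of $D_X$ which do not contain it.

For a center $Z$, we make $\Bl_ZX$ a pair by taking the preimage of $D_X\cup Z$ as its boundary. Thus blowing up a transverse divisor just adds it to the boundary. Strict transforms are denoted by a tilde. If $Z$ is transverse of positive codimension in a stratum $V$, then $\wt V=\Bl_ZV$ is a stratum of $\Bl_ZX$.

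\begin{lem}\label{lem:exchange}
Let $Z\subseteq M$ be centers of $X$, and let $E$ be the exceptional divisor of $\Bl_ZX$. Then $\wt M\subseteq\Bl_ZX$ is a center, and the ideal $I_M$ generates $\O(-E)I_{\wt M}$. The scheme-theoretic preimage $Z'$ of $Z$ in $\Bl_MX$ is a center, and
\[ \Bl_{\wt M}\Bl_ZX=\Bl_{Z'}\Bl_MX \]
as pairs.
\end{lem}

\begin{proof}
At a point of $Z$, the ideal $I_M$ is generated by some boundary equations and by functions whose differentials are independent of those of all the boundary equations. These can be completed to generators of $I_Z$ of the same kind. So there are coordinates in which $I_M=(t_1,\dots,t_p)$, $I_Z=(t_1,\dots,t_q)$, and the boundary components are coordinate hyperplanes. The statements about $\wt M$ and $Z'$ are visible in the standard charts. They show that both iterated blowups are the blowup of $I_ZI_M$. Both boundaries are the preimage of $D_X\cup M$.
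\end{proof}

\subsection{Log smoothness}

Write $\Om_X=\Omega^1_X(\log D_X)$. Functions $x_1,\dots,x_r$ cut out a transverse subscheme of codimension $r$ exactly when the $dx_i$ are independent in the fibers of $\Om_X$ along their common zeros.

\begin{defn}
A morphism of pairs $f:Y\to X$ is \emph{log smooth} if $f^*\Om_X\to\Om_Y$ is injective on every fiber.
\end{defn}

This property is local on $Y$ and stable under composition.

\begin{lem}\label{lem:logsmooth}
Let $X$ be a pair.
\begin{enumerate}
\item\label{ls:stratum} If $\pi:X'\to X$ is the blowup of a stratum of positive codimension, then $\Om_{X'}=\pi^*\Om_X$.
\item\label{ls:transverse} Let $f:Y\to X$ be log smooth and let $W\subseteq X$ be transverse of codimension $r\geq1$. Then $W'=f^{-1}(W)$ is transverse of codimension $r$, and the maps $W'\to W$ and $\Bl_{W'}Y\to\Bl_WX$ are log smooth.
\item\label{ls:delete} A log smooth morphism $Y\to X$ stays log smooth when components are deleted from $D_Y$, provided that it stays a morphism of pairs.
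\item\label{ls:exceptional} The exceptional divisor of the blowup of a center $Z$ is log smooth over $Z$.
\end{enumerate}
\end{lem}

\begin{proof}
For \eqref{ls:stratum}, the charts of the blowup are given by unimodular monomial substitutions in the boundary equations.

For \eqref{ls:transverse}, let $x_1,\dots,x_r$ be local equations of $W$. Their differentials remain independent in $\Om_Y$, so $W'$ is transverse. The sheaves $\Om_W$ and $\Om_{W'}$ are the quotients of $\Om_X|_W$ and $\Om_Y|_{W'}$ by the $dx_i$, so $W'\to W$ is log smooth. If $dx_1,\dots,dx_r,\omega_1,\dots,\omega_m$ is a local basis of $\Om_X$, then
\[ d\log x_1,\ d(x_2/x_1),\ \dots,\ d(x_r/x_1),\ \omega_1,\ \dots,\ \omega_m \]
is a basis of the log forms on the $x_1$-chart of the blowup. This is clear for a basis coming from coordinates, and it follows in general because the $dx_i$ lie in the span of the first $r$ of these forms. Apply this on $X$, and on $Y$ to a basis extending the pulled back one.

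For \eqref{ls:delete}, the map to the log forms for the larger boundary factors through those for the smaller boundary. For \eqref{ls:exceptional}, locally on $Z$ the exceptional divisor is the product of the pair $Z$ with a projective space whose boundary consists of some coordinate hyperplanes.
\end{proof}

\subsection{General fibers}

Let $\Lambda$ be a finite-dimensional vector space, regarded as a pair with empty boundary. Functions $t_1,\dots,t_r$ on an open subset of $X\times\Lambda$ are \emph{fiber coordinates} if their differentials along $\Lambda$ are independent at each point. They then define a smooth map to $X\times\mathbb{A}^r$. Hence adding the divisors $\{t_i=0\}$ to the boundary gives a pair which is log smooth over $X$.

\begin{lem}\label{lem:general}
Let $\cX$ be a pair with a morphism to $\Lambda$, and let $\cZ$ be a center of $\cX$. For general $\lambda\in\Lambda$, the fiber $\cX_\lambda$ is a pair, $\cZ_\lambda$ is a center, and $(\Bl_\cZ\cX)_\lambda=\Bl_{\cZ_\lambda}\cX_\lambda$. Branches, strata and transverse subschemes of strata restrict on the general fiber to objects of the same kind and codimension, possibly empty.
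\end{lem}

\begin{proof}
By generic smoothness, we may shrink $\Lambda$ so that all intersections of boundary components with each other and with the given subscheme are smooth over it, and so that $\cX$ and the subscheme are too. The coordinates of $\Lambda$ at $\lambda$, the boundary equations and the remaining equations of the subscheme are then part of one coordinate system.
\end{proof}

We use this lemma without comment. Removing the script from a letter means passing to the general fiber.

\section{Towers}

In this section we introduce the two moves, and show that sequences of them can be pulled back along log smooth maps.

\subsection{Definitions}

\begin{defn}
An \emph{enlargement} of a pair $X$ is the blowup of a transverse divisor $H$, that is, the morphism $(X,D_X+H)\to(X,D_X)$. An \emph{elementary blowup} is the blowup of $D'\cap D''$, where $D'$ and $D''$ are branches with no common component. A \emph{tower} is a composition of enlargements and elementary blowups. A \emph{zigzag} is a birational map which is a composition of towers of projective pairs and their inverses.
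\end{defn}

The fan of a pair has a ray for each boundary component and a cone for each connected stratum. An elementary blowup realizes the star subdivision of the two-dimensional cones joining rays of $D'$ to rays of $D''$. Its center is the \emph{whole} intersection $D'\cap D''$, which may be disconnected.

\subsection{Monomial ideals}

The next lemma is well known \cite{DP}, \cite{Gow}.

\begin{lem}\label{lem:euclid}
Let $F_1,\dots,F_m$ be effective divisors supported on $D_X$. The ideal $\sum_i\O(-F_i)$ becomes invertible after a sequence of elementary blowups.
\end{lem}

\begin{proof}
By induction we may assume $m=2$. Write $F_1-F_2=\sum n_iD_i$ with the $D_i$ irreducible. Call $\{D_i,D_j\}$ \emph{bad} if $D_i\cap D_j\neq\emptyset$ and $n_in_j<0$. If nothing is bad, then the ideal is invertible. Otherwise give a bad couple the weight $(\max(|n_i|,|n_j|),\min(|n_i|,|n_j|))$, order weights lexicographically, and blow up $D_i\cap D_j$ for a couple of greatest weight $(p,q)$. By symmetry assume $n_i=p$ and $n_j=-q$.

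The couple is separated, and the new components have coefficient $p-q$. If $p=q$, no bad couple is created. If $p>q$, a new bad couple consists of a new component and some $\wt D_l$, where $n_l<0$ and $D_l$ meets $D_i$. Maximality gives $|n_l|\leq q$, so the first entry of its weight is less than $p$. Thus the number of bad couples of greatest weight drops, and the process ends.
\end{proof}

We need one case explicitly.

\begin{example}\label{example:ladder}
Let $A,U_1,\dots,U_l$ be branches, no two with a common component, with local equations $a,u_1,\dots,u_l$. Blow up $A\cap U_1$, then $\wt A\cap\wt U_2$, and so on up to $\wt A\cap\wt U_l$. We call this tower the \emph{ladder} of $(A;U_1,\dots,U_l)$. It is the blowup of the ideal
\[ (a,u_1)\,(a,u_1u_2)\cdots(a,u_1\cdots u_l). \]
Indeed, after the first step we have $a=ea'$ and $u_1=eu_1'$ with $(a',u_1')=(1)$. Hence $(a,u_1\cdots u_i)=e\,(a',u_2\cdots u_i)$, and we conclude by induction. Each center lies generically on just one component of the total transform of $\sum U_i$, so this total transform is reduced.
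\end{example}

\subsection{Base change}\label{section:basechange}

\begin{prop}\label{prop:basechange}
Let $f:Y\to X$ be log smooth and let $X'\to X$ be a tower. There are a tower $Y'\to Y$ and a log smooth morphism $Y'\to X'$ lying over $f$.
\end{prop}

\begin{proof}
It suffices to treat one move. For an enlargement, use Lemma~\ref{lem:logsmooth}\eqref{ls:transverse}. For the blowup of $D'\cap D''$, apply Lemma~\ref{lem:euclid} to $f^*D'$ and $f^*D''$. The resulting pair $Y'$ is log smooth over $X$ and maps to $X'$. The boundary of $X'$ is the preimage of $D_X$, and its log forms are pulled back from $X$. Hence $Y'\to X'$ is a log smooth morphism of pairs.
\end{proof}

\section{Good morphisms}

The purpose of this section is to compare the blowup of an arbitrary center with towers. Being dominated by a tower is not obviously stable under composition, so we work with a stronger property.

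\subsection{A criterion}

\begin{defn}\label{defn:good}
A birational morphism of projective pairs $Y\to X$ is \emph{good} if
\begin{enumerate}
\item[(a)] it is a zigzag, and
\item[(b)] for every tower $U\to Y$, there are a tower $T\to X$ and a morphism of pairs $T\to U$ over $X$.
\end{enumerate}
\end{defn}

Towers are good. A composition of good morphisms is good, as one sees by applying (b) twice.

\begin{prop}\label{prop:criterion}
Let $Y\to X$ be a birational morphism of projective pairs. Let $\cY\to Y\times\Lambda$ be a composition of blowups of centers, and suppose that $\cY\to Y$ is log smooth. If, for general $\lambda$, the morphism $\cY_\lambda\to Y$ is a zigzag and $\cY_\lambda\to X$ is good, then $Y\to X$ is good.
\end{prop}

\begin{proof}
Condition (a) is clear. Given a tower $U\to Y$, Proposition~\ref{prop:basechange} yields a tower $\cU\to\cY$ and a morphism of pairs $\cU\to U$ over $Y$. Now choose $\lambda$ general. Then $\cU_\lambda\to\cY_\lambda$ is a tower. Since $\cY_\lambda\to X$ is good, some tower over $X$ maps to the pair $\cU_\lambda$, and hence to $U$.
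\end{proof}

\subsection{Strata}

\begin{prop}\label{prop:strata}
The blowup of a stratum of positive codimension in a projective pair is good.
\end{prop}

\begin{proof}
Let $Z$ be a union of components of $Z^+=D_1\cap\dots\cap D_s$, and set $Y=\Bl_ZX$. For $s=1$ we have $Y=X$, so assume $s\geq2$.

We first prove (a) for $Z=Z^+$, by induction on $s$. The case $s=2$ holds by definition. For $s>2$, apply Lemma~\ref{lem:exchange} with $M=D_1\cap\dots\cap D_{s-1}$. Both $M$ and $\wt M$ are full intersections of $s-1$ branches, and $Z'$ is the intersection of $\wt D_s$ with the exceptional divisor of $\Bl_MX$. This gives the induction step. For general $Z$, the morphism $\Bl_{Z^+}X\to Y$ is the blowup of the full intersection $\wt D_1\cap\dots\cap\wt D_s$, so (a) follows.

By Lemma~\ref{lem:euclid} there is a sequence of elementary blowups $T_0\to X$ making $I_{Z^+}$, and hence $I_Z$, invertible. The induced map $T_0\to Y$ is log smooth by Lemma~\ref{lem:logsmooth}\eqref{ls:stratum}. Proposition~\ref{prop:basechange} now gives (b).
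\end{proof}

\subsection{Divisors in strata}\label{section:divisors}

Here we treat a transverse divisor in a stratum, assuming that its class extends to the ambient variety. We begin with a stratum of codimension one. The induction is on the following data.

\begin{defn}
Let $V$ be a branch of a projective pair $X$, and let $M\subseteq V$ be a transverse divisor. A \emph{presentation} of $M$ consists of
\begin{enumerate}
\item a reduced divisor $U$ with $V\subseteq U\subseteq D_X$, such that $U-V$ is disjoint from $M$;
\item a line bundle $L$ on $X$ and a section $x\in H^0(U,L|_U)$ with zero scheme $M$;
\item a line bundle $N$ on $X$ and a base point free subspace $\Gamma\subseteq H^0(X,N)$.
\end{enumerate}
We require that $N\otimes L(-U)$ be globally generated, and that $ax$ lift to $H^0(X,N\otimes L)$ for every $a\in\Gamma$. The \emph{size} of the presentation is the dimension of the image of $M$ under the morphism to projective space defined by $\Gamma$.
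\end{defn}

\begin{lem}\label{lem:presentation}
If $M$ has a presentation, then $Y=\Bl_MX\to X$ is good.
\end{lem}

\begin{proof}
We use induction on the size, starting from the trivial case $M=\emptyset$. Let $u$ be the equation of $U$. Choose a linear map $\iota:\Gamma\to H^0(X,N\otimes L)$ with $\iota(a)|_U=ax$, and set
\[ \Theta=H^0(X,N\otimes L(-U)),\qquad \Lambda=\Gamma\times\Theta. \]
On $X\times\Lambda$ we have the universal sections $a$ and $z$ coming from $\Gamma$ and $\Theta$, and the section $h=\iota(a)+zu$. Locally, trivialize the line bundles and lift $x$ to $X$. Then $I_M=(x,u)$ and
\[ h=ax+tu, \]
where $t-z$ does not depend on $\Theta$. Thus $t$ has nonzero differential along $\Theta$ everywhere. Similarly $a$ is a fiber coordinate, so $A=\{a=0\}$ is transverse. The ideal $(ax,u)$ does not depend on the lift of $x$ and is globally defined.

\smallskip
\noindent{\bf Step 1: A tower over $X\times\Lambda$.}
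Write $U=U_1+\dots+U_l$ as a sum of branches with $U_l=V$. Add $A$ to the boundary, and let $\cX_1$ be the ladder of $(A;U_1,\dots,U_l)$. On $\cX_1$ the ideal $(a,u)$ is invertible. Write
\[ a=ma',\qquad u=mu',\qquad (a',u')=(1), \]
so that $u'$ defines $\wt U$. Over a neighborhood of $M$, the ladder is just the blowup of $(a,u)$. There $m$ defines its last exceptional divisor, and $x$ defines a transverse divisor.

Let $H\subseteq\cX_1$ be the zero scheme of $h/m=a'x+tu'$. We claim that $H$ is transverse. Where $u'\neq0$, its equation has nonzero differential along $\Theta$. At a point of $H$ with $u'=0$, the function $a'$ is a unit and $x=0$. The point therefore lies over $M$, and the differential of the equation is a nonzero multiple of $dx$ modulo $du'$. This proves the claim. It also shows that $H\cap\wt U=H\cap\wt V$, with ideal $(x,u')$.

Add $H$ to the boundary and blow up $H\cap\wt V$. We obtain a tower $\cX_2\to X\times\Lambda$. Let $F$ be the last exceptional divisor, with local equation $f$, and write
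\[ x=fx'',\qquad u'=fu'',\qquad (x'',u'')=(1). \]
None of the ideals blown up so far involves $\Theta$. So $\cX_2$ and all its boundary components, other than those of $\wt H$, are products with $\Theta$. The equation of $\wt H$ is $a'x''+tu''$. Where $u''=0$, both $a'$ and $x''$ are units, so $u''$ does not vanish on $\wt H$. Consequently
\begin{equation}\label{eq:moving}
\text{the equation of $\wt H$ has nonzero differential along $\Theta$ at its zeros.}
\end{equation}

\smallskip
\noindent{\bf Step 2: The residual center.}
On $\cX_2$ we have
\[ (x,u)=f\,(x'',mu'')=f\,(x'',m). \]
Let $\cM'$ be the subscheme with ideal $(x'',m)$. It lies over $(M\times\Lambda)\cap A$, and $u''$ is a unit along it. It is contained in the branch $\cV'$ given by the strict transform of the last exceptional divisor of the ladder, and $m$ defines $\cV'$ near it. We may take $x''=x/u'$ along $\cM'$, which is a coordinate in a standard chart of the blowup of $(x,u')$. So $\cM'$ is a transverse divisor of $\cV'$ if $\wt H$ is left out of the boundary. Since $\cM'$ is a product with $\Theta$, it remains transverse when $\wt H$ is included, by \eqref{eq:moving}. Set $\cY=\Bl_{\cM'}\cX_2$.

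\smallskip
\noindent{\bf Step 3: Comparison with $Y$.}
On $\cX_1$ we have $(ax,u)=m\,(x,u')$. Hence the scheme $\cY$ is the blowup of $X\times\Lambda$ along
\[ (x,u)\,(ax,u)\,\prod_{i=1}^l(a,u_1\cdots u_i). \]
Let $e$ be a local equation of the exceptional divisor $E\subseteq Y$. Since $(x/e,u/e)=(1)$, we have $(ax,u)=e\,(a,u/e)$ on $Y\times\Lambda$. By Example~\ref{example:ladder}, $\cY$ is therefore the ladder of
\[ (A;\,U_1,\dots,U_{l-1},\wt V,E) \]
over $Y\times\Lambda$. The boundary of this ladder is the preimage of $D_X\cup A$. The boundary of $\cY$ contains in addition the preimage of $\wt H$, which by \eqref{eq:moving} is locally defined by a fiber coordinate along $\Theta$. It follows that $\cY\to Y\times\Lambda$ is a tower and that $\cY\to Y$ is log smooth.

\smallskip
\noindent{\bf Step 4: The induction.}
Fix a general $\lambda=(a,z)$, and let $\pi:X_2\to X$ be the resulting tower. We give $M'\subseteq V'$ a presentation by taking
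\[ U'=\pi^*U-F,\qquad L'=\pi^*L(-F),\qquad x'=x/f, \]
and pulling back $N$ and $\Gamma$. The divisor $U'$ has equation $mu''=u/f$. It is reduced by Example~\ref{example:ladder}, and it agrees with $V'$ near $M'$. Two local lifts of $x$ differ by a multiple of $u$, so $x'$ is a well-defined section of $L'|_{U'}$. Its zero scheme is $M'$ by Step~2. For $b\in\Gamma$, the section $\iota(b)/f$ lifts $bx'$. Finally, $\pi^*N\otimes L'(-U')$ is the pullback of $N\otimes L(-U)$, so it is globally generated.

Since $\pi(M')\subseteq M\cap\{a=0\}$ and $a\in\Gamma$ is general, either $M'$ is empty or the size has dropped. By induction $\cY_\lambda=\Bl_{M'}X_2\to X_2$ is good, hence so is $\cY_\lambda\to X$. By Step~3, Proposition~\ref{prop:criterion} applies.
\end{proof}

\begin{prop}\label{prop:divisors}
Let $V$ be a stratum of a projective pair $X$. Let $M\subseteq V$ be a transverse divisor such that $\O_V(M)$ is the restriction of a line bundle $L$ on $X$. Then $\Bl_MX\to X$ is good.
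\end{prop}

\begin{proof}
If $V$ has codimension zero, the blowup is an enlargement.

If $V$ has codimension one, choose a very ample $N$ such that $N\otimes L(-V)$ is globally generated and has vanishing $H^1$. Then $U=V$ and $\Gamma=H^0(X,N)$ give a presentation, and Lemma~\ref{lem:presentation} applies.

In higher codimension, Lemma~\ref{lem:exchange} gives $\Bl_{\wt V}\Bl_MX=\Bl_{M'}\Bl_VX$. Here $M'$ is a transverse divisor in the exceptional divisor of $\Bl_VX$, and its class is the restriction of the pullback of $L$. So this pair is good over $X$, by the previous case and Proposition~\ref{prop:strata}. Since $\wt V$ is a stratum, its morphism to $\Bl_MX$ is log smooth and is a zigzag. Apply Proposition~\ref{prop:criterion} with $\Lambda=0$.
\end{proof}

\subsection{Arbitrary centers}\label{section:centers}

The preimage $Z'$ in Lemma~\ref{lem:exchange} can have larger dimension than $Z$, so we cannot use induction on the dimension of the center. We use instead the dimension of a subscheme from which the center is pulled back.

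\begin{defn}
A center $Z$ of a projective pair $X$ has \emph{type} $(d,r)$ if there are
\begin{enumerate}
\item a stratum $V$ of $X$ and a log smooth morphism $g:V\to B$ to a projective pair;
\item a transverse subscheme $W\subseteq B$, of dimension $d$ and codimension $r$, with $Z=g^{-1}(W)$;
\item an ample line bundle $L$ on $B$ such that $g^*L$ is the restriction of a line bundle on $X$.
\end{enumerate}
\end{defn}

Every connected center has a type: let $V=B$ be the smallest stratum containing it, and let $g$ be the identity.

\begin{thm}\label{thm:good}
The blowup of any center of a projective pair is good.
\end{thm}

\begin{proof}
The components of a center can be blown up one at a time. So it suffices to treat a center $Z$ of type $(d,r)$, which we do by lexicographic induction. If $r=0$, then $Z$ is a stratum and Proposition~\ref{prop:strata} applies. Assume $r\geq1$, and let $Y=\Bl_ZX$, with exceptional divisor $E$.

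\smallskip
\noindent{\bf Step 1: Hypersurfaces through $W$.}
Replace $L$ by a power so that $I_W\otimes L$ is globally generated. Let $\Lambda=H^0(B,I_W\otimes L)$, and let $h$ be the universal section on $B\times\Lambda$. Away from $W$, it is locally a fiber coordinate. Near a point of $W$ at which $I_W=(x_1,\dots,x_r)$, we can write
\begin{equation}\label{eq:quadric}
h=x_1y_1+\dots+x_ry_r,
\end{equation}
with the $y_i$ linear on $\Lambda$. By global generation they are fiber coordinates, after shrinking the neighborhood in $B$.

Let $\cW_1\subseteq\cW=W\times\Lambda$ be the zero scheme of the image of $h$ in $(I_W/I_W^2)\otimes L$. It is locally defined by the $x_i$ and the $y_i$, so it is transverse both in $\cW$ and in $B\times\Lambda$. Let $\cB_1=\Bl_{\cW_1}(B\times\Lambda)$, and let $\cH\subseteq\cB_1$ be the divisor obtained by dividing $h$ by the square of the exceptional equation. In the $y_1$-chart its equation is
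\[ \frac{x_1}{y_1}+\sum_{i\geq2}\frac{x_i}{y_1}\,\frac{y_i}{y_1}, \]
and the other charts are symmetric. Thus $\cH$ is transverse, and it contains $\wt\cW$ as a transverse subscheme of codimension $r-1$.

\smallskip
\noindent{\bf Step 2: The family.}
Let $\cZ=Z\times\Lambda$, let $\cZ_1\subseteq\cZ$ be the preimage of $\cW_1$, and put $\cX_1=\Bl_{\cZ_1}(X\times\Lambda)$. The strict transform $\cV_1$ of $V\times\Lambda$ is a stratum of $\cX_1$. By Lemma~\ref{lem:logsmooth}\eqref{ls:transverse} it has a log smooth morphism $g_1$ to $\cB_1$. Hence $\cM=g_1^{-1}(\cH)$ is a transverse divisor in $\cV_1$. The formula for ideals in Lemma~\ref{lem:exchange} shows that $\wt\cZ=g_1^{-1}(\wt\cW)$, so $\wt\cZ\subseteq\cM$.

Let $\cZ_2$ be the preimage of $\wt\cZ$ in $\Bl_\cM\cX_1$, and let $\cG$ be the preimage of $\cZ_1$ in $Y\times\Lambda$. Two applications of Lemma~\ref{lem:exchange} give
\begin{equation}\label{eq:family}
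\cY:=\Bl_{\cZ_2}\Bl_\cM\cX_1=\Bl_{\wt\cM}\Bl_{\wt\cZ}\cX_1=\Bl_{\wt\cM}\Bl_\cG(Y\times\Lambda).
\end{equation}
The center $\wt\cM$ is a transverse divisor in the strict transform of $\cV_1$. In particular, none of its components lies over $Z$.

\smallskip
\noindent{\bf Step 3: $\cY$ is log smooth over $Y$.}
We work over a neighborhood of a point $p\in Y$ and use the last description in \eqref{eq:family}. It suffices to find fiber coordinates such that, when their zero divisors are added to the boundary of $Y\times\Lambda$, both centers become strata. Indeed, $\cY$ with the larger boundary is then log smooth over $Y$ by Lemma~\ref{lem:logsmooth}\eqref{ls:stratum}, and the extra components can be deleted by Lemma~\ref{lem:logsmooth}\eqref{ls:delete}.

If $p\notin E\cup\wt V$, nothing is blown up. If $p\in\wt V\setminus E$, the only center is the zero scheme of $g^*h$ in $V\times\Lambda$. Extend $g^*h$ locally to a function on $X\times\Lambda$ which is linear on $\Lambda$. This is the required fiber coordinate.

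Suppose $p\in E$, and let $e$ be an equation of $E$. Pull back the functions in \eqref{eq:quadric} to $V\times\Lambda$, and extend them in the same way, with the $x_i$ independent of $\Lambda$. Then $\cG$ has ideal $(e,y_1,\dots,y_r)$. If $p\notin\wt V$, this is the only center, and we use the $y_i$. If $p\in\wt V$, then some $x_i/e$ is a unit at $p$, say $x_1/e$. We then use the fiber coordinates
\[ t=\sum_i\frac{x_i}{e}\,y_i,\quad y_2,\ \dots,\ y_r. \]
The center $\cG$ has ideal $(e,t,y_2,\dots,y_r)$, so it is a stratum. Since no component of $\wt\cM$ lies over $Z$, that center is the strict transform of the stratum $(\wt V\times\Lambda)\cap\{t=0\}$. Hence it too is a stratum.

\smallskip
\noindent{\bf Step 4: The induction.}
Fix a general $\lambda$. The morphism $\cY_\lambda\to X$ is obtained by blowing up $Z_1$, $M$ and $Z_2$, and $\cY_\lambda\to Y$ by blowing up $G$ and $\wt M$. We show that all five blowups are good. The subscheme $W_1$ is empty or has dimension $d-r<d$. Write $E_1$ for the exceptional divisor of either $X_1$ or $B_1$. These two divisors have the same pullback to $V_1$.

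The center $Z_1=g^{-1}(W_1)$ is empty or has type $(d-r,2r)$. The center $G$ is the preimage of $W_1$ under $E\to Z\to W$. This morphism is log smooth by Lemma~\ref{lem:logsmooth}, and the pullback of $L|_W$ extends to $Y$. So $G$ is empty or has type $(d-r,r)$.

The center $Z_2$ is the preimage of $\wt W$ under the log smooth morphism $V_2\to M\to H$, where $V_2$ is the exceptional divisor of $\Bl_MX_1$. For large $n$ the line bundle $L^{\otimes n}(-E_1)$ is ample on $B_1$, hence on $H$, and its pullback to $V_2$ extends to $\Bl_MX_1$. So $Z_2$ has type $(d,r-1)$. The induction hypothesis therefore applies to $Z_1$, $G$ and $Z_2$.

Finally, $M$ is a transverse divisor in the stratum $V_1$. Its class is $g_1^*(L(-2E_1))$, which extends to $X_1$. The class of $\wt M$ in the stratum $\wt V_1$ is obtained from this by pulling back and subtracting the restriction of the exceptional divisor of $\Bl_{\wt Z}X_1$, so it extends too. Proposition~\ref{prop:divisors} applies to both centers. Proposition~\ref{prop:criterion} now shows that $Y\to X$ is good.
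\end{proof}

\section{Birational maps}\label{section:main}

The main results follow by applying Theorem~\ref{thm:good} to each step of an ordinary factorization or principalization. Varieties are irreducible in this section.

\subsection{Factorization}

The weak factorization theorem \cite[Theorem~0.1.1]{AKMW} states that a birational map of smooth projective varieties over $k$ is a composition of blowups with smooth irreducible centers and their inverses, with all intermediate varieties smooth and projective.

\begin{thm}\label{thm:factorization}
Every birational map $X\dashrightarrow X'$ of smooth projective varieties over $k$ factors as
\[ X=X_0\dashrightarrow X_1\dashrightarrow\dots\dashrightarrow X_n=X', \]
where the $X_i$ are smooth and projective, and each step or its inverse is the blowup of the intersection of two smooth divisors which meet transversally. More precisely, the map is a zigzag for any choice of simple normal crossings boundaries on $X$ and $X'$.
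\end{thm}

\begin{proof}
Any pair is obtained by enlargements from its underlying variety with empty boundary, so the choice of boundaries does not matter. By weak factorization it suffices to treat the blowup of a smooth subvariety. This is a center for the empty boundary, so its blowup is a zigzag by Theorem~\ref{thm:good}. Forgetting the boundaries gives the first statement.
\end{proof}

\subsection{Resolution of singularities}

We use Hironaka's principalization theorem in the following form \cite{Hir1}, \cite[Chapter~3]{Kol}. For a nonzero ideal $I$ on a connected pair $X$, there is a composition $Y\to X$ of blowups of centers such that $I\O_Y$ is the ideal of a divisor supported on $D_Y$. Recall that transverse divisors count as centers.

\begin{thm}\label{thm:resolution}
Let $X$ be a smooth projective variety over $k$ with a simple normal crossings boundary, and let $I\subseteq\O_X$ be a nonzero ideal. There is a tower $T\to X$ such that $I\O_T$ is the ideal of a divisor supported on the simple normal crossings divisor $D_T$. In particular, every projective birational morphism $X'\to X$ is dominated by a sequence of blowups of transverse intersections of two smooth divisors.
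\end{thm}

\begin{proof}
Hironaka's morphism $Y\to X$ is good by Theorem~\ref{thm:good}. Condition (b), applied to the trivial tower over $Y$, gives a tower $T\to X$ and a morphism of pairs $T\to Y$. This proves the first statement. The second follows because a projective birational morphism to $X$ is the blowup of an ideal.
\end{proof}

\begin{cor}\label{cor:subvarieties}
Let $Z$ be any closed subvariety of codimension $c\geq1$ in a smooth projective variety $X$. There are a tower $T\to X$ and boundary components $F_1,\dots,F_c$ of $T$ such that the smooth complete intersection $F_1\cap\dots\cap F_c$ is irreducible and maps birationally onto $Z$.
\end{cor}

\begin{proof}
Choose effective divisors $H_1,\dots,H_c$ whose equations $h_i$ form a regular system of parameters at the generic point of $Z$. By Theorem~\ref{thm:resolution} there is a tower $T_0\to X$ on which each $H_i$ pulls back to a divisor supported on the boundary.

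Let $\nu$ be the monomial valuation at the generic point of $Z$ which gives the $h_i$ positive real weights, linearly independent over $\QQ$. Its residue field is $k(Z)$. Hence its center $S$ on $T_0$ has function field $k(Z)$, so $S$ has codimension $c$ and maps birationally onto $Z$. At the generic point of $S$, each $h_i$ is a unit times a monomial in the boundary equations. Since the $\nu(h_i)$ are independent, at least $c$ boundary components contain $S$. Thus $S$ is a connected component of an intersection $D_1\cap\dots\cap D_c$ of boundary components.

If $c=1$ we are done. Otherwise put $E_1=D_1$. For $i=2,\dots,c$, blow up $E_{i-1}\cap\wt D_i$ and call the exceptional divisor $E_i$. Let $T$ be the result. The divisor $E_c$ is an iterated $\PP^1$-bundle over $D_1\cap\dots\cap D_c$. Let $F_1$ be its component over $S$, and let $F_i=\wt D_i$ for $i\geq2$. If $u_i$ is a local equation of $D_i$, then $F_1\cap\dots\cap F_c$ lies in the chart in which $F_1$ has equation $u_1$ and $F_i$ has equation $u_i/u_1$. So it maps isomorphically onto $S$.
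\end{proof}

\subsection{Scholium}\label{section:scholium}

Two features of the classical theorems are absent from ours, and neither can be restored.

First, the centers cannot be confined to the locus where the given map fails to be an isomorphism. Consider the blowup of a point $p$ of a threefold $X$. Any nontrivial blowup or blowdown with a center of codimension two changes $X$ along a subset of positive dimension. So no factorization as in Theorem~\ref{thm:factorization} leaves $X\setminus\{p\}$ untouched.

Second, the centers in Theorem~\ref{thm:resolution} cannot all be connected. Suppose $D'\cap D''$ is connected. The Picard group of its blowup is generated by pullbacks and the exceptional divisor $E$, and the powers of $E$ push forward to polynomials in $D'$ and $D''$. So a tower with connected centers pushes the subring of the Chow ring generated by divisors into the corresponding subring for $X$. If such a tower dominates the blowup of a smooth subvariety $Z$ of codimension $c$, then $[Z]$ lies in this subring, because up to sign it is the pushforward of the $c$-th power of the exceptional divisor. This fails for a plane in a smooth quadric fourfold.

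\end{document}
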